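\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\vbl}{\mathsf{vbl}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Toggle}{\textsf{Toggle}}

\title{Perfect Sampling for Lov\'asz Local Lemma\\ at the Literal-Degree Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a perfect sampler for constraint satisfaction problems (CSPs) that works beyond the condition $p\Delta^2\lesssim1$, where $p$ is the violation probability and $\Delta$ is the constraint degree. Its expected running time is linear in the number of variables. Let $\ell$ be the maximum number of constraints in which a literal (a variable together with a value) occurs.
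\begin{itemize}
\item For atomic CSPs under the uniform distribution, $p(\ell^2+\Delta)\lesssim1$ suffices. Both terms are necessary unless $\mathsf{NP}=\mathsf{RP}$.
\item For atomic CSPs under an arbitrary product distribution, $p(\ell^2+\Delta\sqrt\ell)\lesssim1$ suffices.
\item For arbitrary predicates with truth tables of size $\poly(1/p)$, under the uniform distribution, $pd^2\lesssim1$ suffices, where $d$ is the variable degree. This is again optimal.
\end{itemize}
The main tool is a signed expansion in which partially assigned constraints read independent \emph{ghost} values, while all other constraints keep reading the real ones.
\end{abstract}

\section{Introduction}

A \emph{constraint satisfaction problem} (CSP) consists of independent random variables and of constraints, each forbidding some assignments of a few variables. Suppose that every constraint is violated with probability at most $p$ and shares variables with at most $\Delta$ constraints, itself included. If $ep\Delta\le1$, then the Lov\'asz local lemma \cite{EL75} shows that a solution exists, and the Moser--Tardos algorithm \cite{MT10} finds one. We study the harder task of \emph{perfect sampling}: output a solution whose law is exactly the product distribution conditioned on all constraints being satisfied.

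\subsection{Sampling Lov\'asz Local Lemma}

Let $n$ be the number of variables, $k$ the maximum number of variables in a constraint, $Q$ the maximum domain size, and $d$ the maximum number of constraints on a variable. A CSP is \emph{atomic} if each constraint forbids exactly one assignment of its variables. The symbol $\lesssim$ hides a small constant factor.

The subject began with Moitra's approximate sampler \cite{Moi19} and the partial rejection sampling of Guo, Jerrum and Liu \cite{GJL19}. He, Sun and Wu \cite{HSW21} gave a perfect sampler for atomic CSPs with expected time $\poly(k,Q,\Delta)\cdot n\log n$. It needs $p^{0.175}\Delta\lesssim1$ under the uniform distribution, and its exponent tends to $0$ as the distribution becomes more biased. After progress in \cite{HWY22,WY24}, Liu, Wang, Yin, Zhang and Zhou \cite{LWYZZ26} obtained a near-linear-time perfect sampler for all CSPs with $4ep\Delta^2\le1$, under the uniform distribution. Achlioptas \cite{Ach26} and Jain, Mizgerd and Pham \cite{JMP26} gave approximate samplers at the same scale, also under asymmetric conditions.

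Among conditions on $p$ and $\Delta$ alone, $p\Delta^2\lesssim1$ is optimal \cite{BGGGS19}. In the hard instances, however, a constant fraction of the neighbors of a constraint share one literal with it. In general $\Delta$ can exceed the number of occurrences of a literal by a factor of about $kQ$. For monotone $k$-CNF formulas this loss was known to be avoidable: $d\lesssim2^{k/2}$ suffices for approximate \cite{HSZ19} and perfect \cite{QWZ22} sampling, whereas $p\Delta^2\lesssim1$ only gives $d\lesssim2^{k/2}/k$.

\begin{table}[ht]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
Method & Instances & Condition & Output\\
\hline
\cite{HSW21} & atomic, uniform & $p^{0.175}\Delta\lesssim1$ & perfect\\
\cite{HWY22} & general, uniform & $kQ^2p\Delta^5\lesssim1$ & approximate\\
\cite{LWYZZ26} & general, uniform & $p\Delta^2\lesssim1$ & perfect\\
\cite{JMP26} & general, any distribution & $p\Delta^2\lesssim1$ & approximate\\
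\hline
Theorem~\ref{thm:atomic} & atomic, uniform & $p(\ell^2+\Delta)\lesssim1$ & perfect\\
Theorem~\ref{thm:atomic} & atomic, any distribution & $p(\ell^2+\Delta\sqrt\ell)\lesssim1$ & perfect\\
Theorem~\ref{thm:general} & tables of size $\poly(1/p)$, uniform & $pd^2\lesssim1$ & perfect\\
\hline
\end{tabular}
\caption{Samplers in the local lemma regime. Always $\ell\le d\le\Delta$.}
\end{table}

\subsection{Our Results}

A \emph{literal} is a pair $(v,a)$ of a variable and a value. It \emph{occurs} in a constraint if some forbidden assignment sets $v$ to $a$. The \emph{literal degree} $\ell$ is the maximum number of constraints in which one literal occurs. Let $\kappa$ be the largest ratio between the probabilities of two values of one variable, so that $\kappa=1$ in the uniform case.

\begin{theorem}[Theorem~\ref{thm:atomic}, Informal]\label{thm:intro}
For an atomic CSP with
\[
p\,(\kappa\ell^2+\Delta)\lesssim1\qquad\text{or}\qquad p\,(\ell^2+\Delta\sqrt\ell)\lesssim1,
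\]
a perfect sample can be drawn in expected time $\poly(k,Q,\Delta)\cdot n$.
\end{theorem}

The second condition does not involve $\kappa$. It follows from the hypothesis of the main theorem of \cite{HSW21}, which implies $p\Delta^3\le10^{-6}$. Up to the constant, it also follows from $p\Delta^2\lesssim1$. Under the uniform distribution the first condition is optimal in both terms (Proposition~\ref{prop:hard}). In particular, when $\ell\le\sqrt\Delta$, perfect sampling is possible within a constant factor of the \emph{existence} threshold.

Splitting a general constraint into atomic ones multiplies $\ell$ by up to the number of forbidden assignments. The next result avoids this loss.

\begin{theorem}[Theorem~\ref{thm:general}, Informal]\label{thm:intro2}
For every $b\ge1$ there is $c_b>0$ with the following property. Consider a CSP with arbitrary constraints, in which every assignment of the variables of a constraint has probability at least $p^b$. If $pd^2\le c_b$, then a perfect sample can be drawn in expected time linear in $n$ and polynomial in $Q$, $\Delta$ and the size of a truth table.
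\end{theorem}

We add three comments.
\begin{itemize}
\item \textbf{$k$-CNF and Hypergraph Coloring.} Theorem~\ref{thm:intro} gives linear-time perfect samplers up to degrees $\Omega(2^{k/2})$ and $\Omega(Q^{k/2})$ respectively (Corollary~\ref{cor:uniform}). These are the orders of the hardness bounds in \cite{BGGGS19} and, for even $k$ and $Q$, in \cite{GGW23}.
\item \textbf{Dynamic Sampling.} The algorithm updates a perfect sample under the insertion or deletion of a constraint in expected time independent of $n$.
\item \textbf{What Remains Open.} One would like $p(\ell^2+\Delta)\lesssim1$ to suffice for atomic CSPs under every distribution. We prove this when $\kappa=O(1)$, when $\ell=O(1)$, and when $\Delta=O(\ell^{3/2})$. In the remaining range we lose a factor of at most $\sqrt\ell$. We also do not know how to remove the parameter $b$ from Theorem~\ref{thm:intro2}. Our constants are not optimized, and the one in \cite{LWYZZ26} is better when $\ell$ is comparable to $\Delta$.
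\end{itemize}

\subsection{Proof Overview}

We insert the constraints one at a time, as in \cite{WY24}. To insert $C$ into a set $S$, we expand the measure of the solutions of $S\cup\{C\}$ as a signed sum of solution measures of subsets of $S$. If the correction terms have total weight $O(p)$, the expansion can be turned into a sampler.

This architecture is due to \cite{LWYZZ26}: separate the terms by sign, produce the terms of one sign by deleting constraints recursively, transfer them to the other sign, and reinsert. Our transfer is a random walk in the manner of the involution principle \cite{GM81}. Its analysis is the absorption argument used in \cite{Ach26}. What is new here is the expansion, which replaces the $2$-tree expansion of \cite{LWYZZ26}.

\paragraph*{Subtraction.}
Consider a $k$-CNF formula. Fixing the forbidden assignment of $C$ shortens the neighboring clauses; we call them \emph{remnants}. Inclusion--exclusion removes a remnant of violation probability $\theta$ at the price of a factor $1+O(\theta)$ in the total weight. This is affordable when $\theta\lesssim1/\ell$. But $\ell$ remnants may have $\theta=1/2$, and then the price is exponential.

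\paragraph*{Ghost Values.}
For such remnants we pick a variable $v$ and substitute an independent copy of it \emph{in the remnants only}. This creates no new remnants. The error is a covariance, which we expose by swapping the real and ghost values, as in the Efron--Stein inequality \cite{ES81}. It vanishes unless an intact clause on $v$ is violated, so it has weight $O(\ell p)$ per remnant. Meanwhile each remnant on $v$ disappears with probability $1/2$. Only $O(\ell)$ neighbors of a clause can lose half of their literals, so the total price is $\exp(O(p\ell^2+p\Delta))$.

A potential function makes this count valid at every depth of the expansion. Biased variables and general predicates each need one more argument.

\paragraph*{Organization.}
Section~\ref{sec:prelim} defines good expansions. Sections~\ref{sec:sub} and~\ref{sec:alg} turn any good expansion into a perfect sampler. Section~\ref{sec:app} constructs the expansions and shows optimality.

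\section{Preliminaries}\label{sec:prelim}

Running times count exact operations on real numbers, including drawing a uniform number from $[0,1]$.

\paragraph*{Constraint Satisfaction Problems.}
Each variable $v\in V$ has a finite domain $\Omega_v$ with at least two values, and a distribution $\pi_v$ of full support. We write $\Omega_U=\prod_{v\in U}\Omega_v$, and $\pi$ for the product distribution on any $\Omega_U$. A partial assignment $y$ is viewed as a set of literals. Thus $x\supseteq y$ means that $x$ extends $y$, and $\pi(y)$ is the probability of this event.

A constraint $C\in\Ccal$ has a nonempty scope $\vbl(C)$ and a nonempty set $F(C)\subseteq\Omega_{\vbl(C)}$ of forbidden assignments. Let $f_C$ be the indicator that $C$ is violated, and let $\pi(C)$ be its mean. We identify an atomic constraint with its forbidden assignment. The parameters $p,k,Q,d,\Delta,\ell,\kappa$ are as in the introduction, and any upper bounds on them may be used.

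For $S\subseteq\Ccal$ put
\[
m_S(x)=\pi(x)\prod_{C\in S}(1-f_C(x)),\qquad Z_S=\sum_xm_S(x),\qquad \mu_S=m_S/Z_S.
\]
Our goal is to sample from $\mu_\Ccal$. Throughout, $\gamma=8p$.

\paragraph*{Lov\'asz Local Lemma.}
If $p\Delta\le1/16$, then $p\le\gamma(1-\gamma)^\Delta$. The conditional form of the local lemma then gives the following.

\begin{fact}[\cite{EL75}; {\cite[Theorem 2.1]{HSS11}}]\label{fct:lll}
If $p\Delta\le1/16$, then $Z_{S\cup\{C\}}\ge(1-\gamma)Z_S>0$ for all $S\subseteq\Ccal$ and $C\in\Ccal$.
\end{fact}

\paragraph*{States.}
The \emph{restriction} $C|_y$ is obtained by substituting $y$ in $C$ and removing the assigned variables from its scope. A restriction that cannot be violated is always discarded.

A \emph{state} $\sigma=(S_\sigma,P_\sigma)$ consists of a set $S_\sigma\subseteq\Ccal$ of \emph{intact} constraints and a list $P_\sigma$ of \emph{remnants}. The remnants are restrictions of distinct constraints outside $S_\sigma$, called their \emph{origins}. Intact constraints and remnants together are the \emph{members} of $\sigma$. Note that a literal occurs in at most $\ell$ members. Put
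\[
W_\sigma=\prod_{B\text{ a member of }\sigma}(1-f_B),\qquad m_\sigma=\pi W_\sigma .
\]

\emph{Pinning} $y$ produces the state $\sigma[y]$, in which every member that shares a variable with $y$ is restricted by $y$ and is a remnant. Thus $W_{\sigma[y]}$ does not depend on the variables of $y$, and it equals $W_\sigma$ on $\{x\supseteq y\}$.

\paragraph*{Rules.}
Fix $U\subseteq V$ and consider pairs $(x,z)\in\Omega_V\times\Omega_U$. We call $z$ the \emph{ghost}. The \emph{swap} exchanges $x_U$ and $z$, and it preserves the product distribution. For functions of $(x,z)$, write $g\approx g'$ if $g-g'$ changes sign under the swap.

\begin{definition}[Rule]
A \emph{rule} at $\sigma$ is a set $U$ together with a finite identity
\begin{equation}\label{eq:rule}
W_\sigma(x)\approx\sum_i\varepsilon_iT_i(x,z),\qquad T_i(x,z)=\one[z\in G_i]\,\one[x\supseteq y_i]\,W_{\sigma_i'}(x).
\end{equation}
Here $\varepsilon_i=\pm1$, $G_i\subseteq\Omega_U$, $y_i$ is a partial assignment, and $\sigma_i'$ is a state. Term $i$ has \emph{child} $\sigma_i=\sigma'_i[y_i]$ and \emph{weight} $w_i=\pi(G_i)\pi(y_i)$. It is a \emph{main term}, with $h_i=0$, if $y_i=\emptyset$. Otherwise it is a \emph{correction}, with $h_i=1$.
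\end{definition}

We omit a term if $G_i=\emptyset$ or if its child has a violated remnant with empty scope, since such a term is zero. The simplest rule is the \emph{subtraction} of a remnant $R$. It has $U=\emptyset$ and reads
\begin{equation}\label{eq:subtract}
W_\sigma(x)=W_{\sigma-R}(x)-\sum_{y\in F(R)}\one[x\supseteq y]\,W_{\sigma-R}(x).
\end{equation}

\paragraph*{Expansions.}
An \emph{expansion} specifies a tree $\Tcal(S,C)$ for every $S\subseteq\Ccal$ and $C\in\Ccal\setminus S$. Its root is $\rho=(S,\{C\})$, where we subtract $C$. Every other node that has a remnant is given a rule, which determines its children. The nodes without remnants are the leaves.

The main child of the root is the leaf $\lambda_0=(S,\emptyset)$. We call all nodes except $\rho$ and $\lambda_0$ \emph{proper}. The weight $w(\sigma)$ and the sign of a node are the products of the $w_i$ and of the $\varepsilon_i$ along its path from the root. Let $h(\sigma)$ be the number of corrections on this path.

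\begin{definition}[Good Expansion]
Let $L\ge\Delta$. An expansion is \emph{$L$-good} if there is a potential $\Psi\ge1$ on the nodes, equal to $1$ on the leaves, such that the following hold.
\begin{itemize}
\item[(G1)] The corrections at the root satisfy $\sum_i4w_i\Psi(\sigma_i)\le\gamma$. Every other internal node satisfies
\[
\sum_iw_i4^{h_i}\Psi(\sigma_i)\le\Psi(\sigma).
\]
\item[(G2)] A main term keeps the intact set. A correction replaces it by a subset, losing at most $L$ constraints, and at most $L-1$ at the root. Every term strictly decreases $(k+1)|S_\sigma|+\sum_{R\in P_\sigma}|\vbl(R)|$.
\end{itemize}
\end{definition}

\begin{fact}\label{fct:sums}
In an $L$-good expansion the trees are finite, and every proper node satisfies $|(S\cup\{C\})\setminus S_\sigma|\le Lh(\sigma)$. Moreover,
\[
\sum_{\text{proper leaves }\lambda}w(\lambda)4^{h(\lambda)}\le\gamma,
\qquad
\sum_{\text{proper }\sigma}(h(\sigma)+1)\,w(\sigma)2^{h(\sigma)}\Psi(\sigma)=O(\gamma kL).
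\]
\end{fact}
\begin{proof}
The first two claims follow from (G2), which also shows that a proper node has depth at most $(k+1)Lh(\sigma)$. By (G1), the sum of $w4^h\Psi$ over any antichain of proper nodes is at most $\gamma$. Applied to the leaves, this gives the first sum. Applied to each depth $t$, it bounds the second sum by $\gamma\sum_{t\ge1}\max_{h\ge t/((k+1)L)}(h+1)2^{-h}=O(\gamma kL)$.
\end{proof}

\section{Useful Subroutines}\label{sec:sub}

Fix a tree $\Tcal(S,C)$ of a good expansion. It is never built in full.

\subsection{A \textsf{Transport} Subroutine}

Regard $W_\sigma$ as a term $T_0$ with $y_0=\emptyset$, $G_0=\Omega_U$ and $\sigma_0=\sigma$. Then \eqref{eq:rule} becomes
\begin{equation}\label{eq:sides}
T_0+\sum_{\varepsilon_i=-1}T_i\approx\sum_{\varepsilon_i=+1}T_i.
\end{equation}
Given a pair $(\sigma_i,x)$ with $W_{\sigma_i}(x)=1$, we \emph{cross} this identity as follows.
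\begin{enumerate}
\item Overwrite $x$ by $y_i$, and draw $z\sim\pi(\cdot\mid G_i)$.
\item Consider the two points $(x,z)$ and its swap. Among all choices of such a point $(x',z')$ and of a term $j$ on the other side with $T_j(x',z')=1$, pick one uniformly.
\item Resample the variables of $y_j$ in $x'$ from $\pi$, and output $(\sigma_j,x')$.
\end{enumerate}

\begin{lemma}\label{lem:cross}
Crossing maps the measure $(i,x)\mapsto w_im_{\sigma_i}(x)$ on either side of \eqref{eq:sides} to the corresponding measure on the other side.
\end{lemma}
\begin{proof}
Since $W_{\sigma_i}$ ignores the variables of $y_i$, Step 1 produces the measure $T_i(x,z)\pi(x)\pi(z)$. On an orbit of the swap, $\pi(x)\pi(z)$ is constant. By \eqref{eq:sides}, the two sides have equally many pairs of a term and a point of the orbit with value $1$. So Step 2 produces the measure $T_j(x',z')\pi(x')\pi(z')$ on the other side. Step 3 turns it into $w_jm_{\sigma_j}$.
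\end{proof}

Call the root and the leaves \emph{terminals}. A terminal occurs in one identity. Every other node occurs in two, its own and its parent's. The subroutine \textsf{Transport} starts at a terminal and crosses its identity. Whenever it arrives at a non-terminal node, it crosses the other identity of that node. It stops on arriving at a terminal.

We divide the terminals into two \emph{classes}. One consists of the root and the negative leaves. The other consists of the positive leaves, including $\lambda_0$. Put $M(\sigma,x)=w(\sigma)m_\sigma(x)$.

\begin{proposition}\label{prop:transport}
Start \textsf{Transport} from the restriction of $M$ to one class. Then it halts almost surely, and its output measure is the restriction of $M$ to the other class. The total measure of its visits to $(\sigma,x)$ is at most $M(\sigma,x)$.
\end{proposition}
\begin{proof}
Suppose we start in the class of the root; otherwise reverse all directions. Direct \eqref{eq:sides} from left to right at positive nodes, and from right to left at negative nodes. Then a positive node is an output of its parent's identity and an input of its own. For a negative node the reverse holds. Hence the walk follows these directions, from the starting class to the other one.

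Let $a$ be the starting measure, and let $K$ be the one-step kernel, set to zero on the final class. Lemma~\ref{lem:cross} gives $M=a+MK$, and so $\sum_{t\ge0}aK^t\le M$. This is the bound on visits. Since $M$ is finite, the walk halts almost surely, and its output measure is at most $M$ on the final class. Summing $M=a+MK$ shows that $M$ gives the final class the same total mass as $a$. Therefore equality holds.
\end{proof}

\subsection{A \textsf{LeafSampling} Subroutine}

The subroutine \textsf{LeafSampling} does not read the current assignment. At the root it chooses correction $i$ with probability $2w_i\Psi(\sigma_i)/\gamma$. At any other internal node $\sigma$ it chooses term $i$ with probability $w_i2^{h_i}\Psi(\sigma_i)/\Psi(\sigma)$. By (G1) these probabilities sum to at most $1$, and with the remaining probability it returns nothing. Otherwise it moves to the chosen child, and returns it if it is a leaf. Multiplying along a path gives the following.

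\begin{fact}\label{fct:leaf}
\textsf{LeafSampling} visits a proper node $\sigma$ with probability $w(\sigma)2^{h(\sigma)}\Psi(\sigma)/\gamma$.
\end{fact}

An expansion has \emph{cost} $\tau$ if, at each node $\sigma$, one crossing of its identity and one step of \textsf{LeafSampling} each take expected time at most $(h(\sigma)+1)\tau$.

\section{The \textsf{PerfectSampling} Algorithm}\label{sec:alg}

The algorithm \textsf{PerfectSampling} draws $X\sim\pi$ and then inserts the constraints one at a time. For each constraint, it calls the subroutine \Toggle{} below until the call succeeds.

\begin{theorem}\label{thm:sampler}
Suppose that the CSP has an $L$-good expansion of cost $\tau$, with $pL\le1/24$.
\begin{itemize}
\item \textsc{Correctness.} \textsf{PerfectSampling} halts almost surely, and its output has law $\mu_\Ccal$.
\item \textsc{Efficiency.} Its expected running time is $O(Qn+k\tau|\Ccal|)$.
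\end{itemize}
\end{theorem}

In this section we assume these hypotheses. Then $(1-\gamma)^{-L}\le2$, and Fact~\ref{fct:lll} applies.

\subsection{The \Toggle{} Subroutine}

A call $\Toggle(T,C)$ acts on the current assignment $X$ and tries to replace the current set $T$ by $T'=T\triangle\{C\}$. It uses the tree $\Tcal(T\setminus\{C\},C)$. If $C\in T$, then $\rho$ is the \emph{home} terminal and $\lambda_0$ is the \emph{target}; otherwise the roles are exchanged. So the home terminal has measure $m_T$ and the target has measure $m_{T'}$.

To \emph{restore} $T$ from a subset means to insert the missing constraints one at a time, repeating \Toggle{} for each until it succeeds. The call proceeds as follows.
\begin{enumerate}
\item With probability $1-\gamma$, let $\lambda$ be the home terminal and go to Step 4.
\item Run \textsf{LeafSampling}. Fail unless it returns a leaf $\lambda$ in the class of the home terminal. Put $N=|T\setminus S_\lambda|$. Continue with probability $(1-\gamma)^{1-N}2^{-h(\lambda)}$, and fail otherwise.
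\item Delete the constraints of $T\setminus S_\lambda$ in turn, with one call of \Toggle{} each. If one of these calls fails, restore $T$ and fail.
\item Let $(\lambda',X)$ be the output of \textsf{Transport} started at $(\lambda,X)$. If $\lambda'$ is the target, succeed. Otherwise restore $T$ from $S_{\lambda'}$ and fail.
\end{enumerate}
The probability in Step 2 is at most $1$, because $N\le Lh(\lambda)$.

\begin{proposition}\label{prop:toggle}
If $X\sim\mu_T$, then $\Toggle(T,C)$ has expected running time $O(k\tau)$, and
\begin{itemize}
\item[(1)] it succeeds with output $x$ with probability $(1-\gamma)m_{T'}(x)/Z_T$;
\item[(2)] conditioned on failure, its output has law $\mu_T$.
\end{itemize}
\end{proposition}
\begin{proof}
By Fact~\ref{fct:lll}, the total probability in (1) lies between $(1-\gamma)^2\ge1/2$ and $1$. So there is an idealized oracle $\Toggle_0$ satisfying (1) and (2). Let $\Toggle_r$ execute Steps 1--4, using $\Toggle_{r-1}$ for its inner calls. We first prove (1) and (2) for $\Toggle_r$, by induction on $r$.

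By Fact~\ref{fct:leaf}, Step 3 is entered with a given proper leaf $\lambda$ of the home class with probability $w(\lambda)(1-\gamma)^{1-N}$, independently of $X$. Applying (1) $N$ times, all deletions succeed and leave $X=x$ with conditional probability $(1-\gamma)^Nm_\lambda(x)/Z_T$. Together with Step 1, the input of Step 4 therefore has measure $(1-\gamma)M/Z_T$ on the home class. By Proposition~\ref{prop:transport}, its output has measure $(1-\gamma)M/Z_T$ on the other class. At the target, this is (1).

A failure in Step 2 leaves $X\sim\mu_T$. Every other failure begins by restoring from a sample of $\mu_{S'}$, where $S'\subseteq T$ is the current set. In Step 3 this holds by (2) for the failed call. In Step 4 it holds conditionally on $\lambda'$. Restoring then produces $\mu_T$, which proves (2).

Next we count inner calls. Facts~\ref{fct:lll} and~\ref{fct:sums} give
\begin{equation}\label{eq:mass}
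\sum_xm_\sigma(x)\le Z_{S_\sigma}\le2^{h(\sigma)}Z_T\qquad\text{for every proper node }\sigma.
\end{equation}
So a proper leaf $\lambda$ is used in Step 3, or reached in Step 4, with probability at most $w(\lambda)2^{h(\lambda)}$. It causes at most $Lh(\lambda)$ deletion calls, and at most $2Lh(\lambda)$ insertion calls in expectation. Since $2h\le2^h$, the expected number of inner calls is at most
\[
\sum_\lambda3Lh(\lambda)\,w(\lambda)2^{h(\lambda)}\le\tfrac32L\gamma\le\tfrac12 .
\]
By Proposition~\ref{prop:transport}, \eqref{eq:mass}, and Facts~\ref{fct:leaf} and~\ref{fct:sums}, the expected time outside the inner calls is $O(\tau+\gamma kL\tau)=O(k\tau)$.

Label each inner call by its step, the leaf $\lambda$ or $\lambda'$ of that step, and the outcomes of the earlier inner calls in that step. We have seen that, conditioned on its label, a call receives an exact sample for its current set. Expected costs are linear in the law of the input, so the two bounds apply recursively. Hence $\Toggle_r$ makes at most $2^{-j}$ calls at depth $j$ in expectation, and does $O(k\tau)$ expected work outside the oracle.

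Finally, \Toggle{} agrees with $\Toggle_r$ until the first call at depth $r$, which happens with probability at most $2^{-r}$. Letting $r\to\infty$ gives (1) and (2). Monotone convergence gives the time bound.
\end{proof}

\subsection{Putting Everything Together}

\begin{proof}[Proof of Theorem~\ref{thm:sampler}]
Initially $X\sim\mu_\emptyset$. By Proposition~\ref{prop:toggle}, repeating $\Toggle(T,C)$ until success takes at most two calls in expectation, and turns $\mu_T$ into $\mu_{T\triangle\{C\}}$. Apply this to each constraint in turn. The same step also performs a deletion, which gives the claim on dynamic sampling.
\end{proof}

\section{Applications}\label{sec:app}

We now construct good expansions. Whenever a rule involves a choice of a remnant, a variable or an ordering, we use a fixed order.

\subsection{The Potential and Two Basic Rules}\label{sec:basic}

Both applications use numbers $b\ge1$ and $\eta$ with
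\begin{equation}\label{eq:param}
p\Delta\le2^{-8},\qquad\sqrt p\le\eta\le\frac1{128\,b\,\ell}.
\end{equation}
Put $\bar\pi(y)=\max\{\pi(y),p^{2b}\}$. In the first application the constraints are atomic. In the second, every assignment that we pin has $\bar\pi(y)=\pi(y)$. In both cases every member $B$ satisfies
\begin{equation}\label{eq:bar}
\sum_{y\in F(B)}\bar\pi(y)\le\max\{\pi(B),p\}.
\end{equation}

Each remnant $R$ carries a \emph{credit} $g(R)$. It is $16$ when the remnant is created and is inherited under restriction. Some rules will lower it, but never below $8$. Define
\[
t(\theta)=\min\Big\{1,\max\Big\{0,\frac{\ln(\theta/p)}{\ln(\eta/p)}\Big\}\Big\},\qquad
\psi(R)=g(R)\big(p+\eta\,t(\pi(R))\big),\qquad
\Psi(\sigma)=\exp\sum_{R\in P_\sigma}\psi(R).
\]

\begin{lemma}[Pinning]\label{lem:pin}
If the variables of $y$ lie in the union of two scopes, then $\pi(y)\Psi(\sigma[y])\le2\bar\pi(y)\Psi(\sigma)$.
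\end{lemma}
\begin{proof}
At most $2\Delta$ intact constraints become remnants. Before being restricted, they add at most $32p\Delta\le1/8$ to $\ln\Psi$.

Consider a member $B$ whose restriction is not discarded, and let $y_B$ be the part of $y$ in its scope. Then every literal of $y_B$ occurs in $B$, and $\pi(B|_y)\le\pi(B)/\pi(y_B)$. Each literal occurs in at most $\ell$ members, so $\sum_B\ln(1/\pi(y_B))\le\ell\ln(1/\pi(y))$.

The function $t$ is nondecreasing, and it is $2/\ln(1/p)$-Lipschitz in $\ln\theta$ because $\eta\ge\sqrt p$. Therefore $\Psi(\sigma[y])\le e^{1/8}\pi(y)^{-\xi}\Psi(\sigma)$, where
\[
\xi=\frac{32\eta\ell}{\ln(1/p)}\le\frac1{4b\ln(1/p)}<1.
\]
Finally $\pi(y)^{1-\xi}\le\bar\pi(y)\,p^{-2b\xi}\le e^{1/2}\bar\pi(y)$, and $e^{5/8}<2$.
\end{proof}

All our corrections pin within two scopes. So a correction contributes at most
\begin{equation}\label{eq:corr}
8\,\pi(G_i)\,\bar\pi(y_i)\,\Psi(\sigma_i')
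\end{equation}
to the sum in (G1).

\paragraph*{Rule 1: Small Remnants.}
If some remnant has $\theta=\pi(R)<\eta$, subtract it by \eqref{eq:subtract}.

Convexity of the exponential gives $\max\{\theta,p\}\le p+\eta\,t(\theta)$, so $\psi(R)\ge8\max\{\theta,p\}$. By \eqref{eq:bar} and \eqref{eq:corr}, the sum in (G1) is at most
\[
e^{-\psi(R)}\big(1+8\max\{\theta,p\}\big)\Psi(\sigma)\le\Psi(\sigma).
\]
At the root, the same estimate bounds the corrections by $8p=\gamma$.

All later rules are used only when every remnant has $\pi(R)\ge\eta$. Then $t=1$ for every remnant, so \emph{restricting remnants cannot increase $\Psi$}.

\paragraph*{The Ghost Identity.}
Given $U$, write $W_\sigma=D\cdot A(x_U)B(x_U)$. Here $A$ collects the factors of the remnants meeting $U$, and $B$ collects those of the intact constraints $C_1,\dots,C_s$ meeting $U$. The factor $D$ does not depend on $x_U$. We suppress the dependence on the variables outside $U$, and write $\bar A=1-A$ and $\bar B=1-B$. Then
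\begin{equation}\label{eq:ghost}
A(x_U)B(x_U)\approx A(z)B(x_U)+\big(A(z)-A(x_U)\big)\bar B(x_U),
\end{equation}
because the two sides differ by $A(x_U)-A(z)$. We expand $\bar B$ according to the first violated constraint:
\begin{equation}\label{eq:first}
\bar B=\sum_{i=1}^sf_{C_i}\prod_{j<i}(1-f_{C_j}).
\end{equation}

Write $\sigma=(S,P)$ and $S_i=S\setminus\{C_i,\dots,C_s\}$. Multiplying \eqref{eq:ghost} by $D$ gives the \emph{plain ghost rule} on $U$:
\[
W_\sigma(x)\approx W_{(S,P|_z)}(x)+\sum_{i=1}^s\sum_{y\in F(C_i)}\one[x\supseteq y]\Big(W_{(S_i,P|_z)}(x)-W_{(S_i,P)}(x)\Big).
\]
An expression involving $P|_z$ stands for one term for each value of $z$. By \eqref{eq:bar} and \eqref{eq:corr}, the corrections contribute at most $16ps\,\Psi(\sigma)$ to (G1).

\paragraph*{Rule 2: Large Remnants.}
If Rule 1 does not apply and some remnant has $\pi(R)\ge16p\Delta$, use the plain ghost rule on $U=\vbl(R)$.

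The main term is omitted when $z$ violates $R$. So the main terms contribute at most $(1-\pi(R))\Psi(\sigma)$. Since $s\le\Delta$, (G1) holds.

\medskip
It remains to treat the states in which
\begin{equation}\label{eq:middle}
\eta\le\pi(R)<16p\Delta\qquad\text{for every remnant }R.
\end{equation}

\subsection{Atomic Constraint Satisfaction Problems}

\begin{theorem}\label{thm:atomic}
Suppose that an atomic CSP satisfies one of the following conditions:
\begin{itemize}
\item[(a)] $\kappa p\ell^2\le2^{-14}$ and $p\Delta\le2^{-8}$;
\item[(b)] $p\ell^2\le2^{-14}$ and $p\Delta\sqrt\ell\le2^{-8}$.
\end{itemize}
Then a sample of law exactly $\mu_\Ccal$ can be drawn in expected time $\poly(k,Q,\Delta)\cdot n$.
\end{theorem}

Take $b=1$ and $\eta=1/(128\ell)$, so that \eqref{eq:param} holds.

\paragraph*{Rule 3: Anchored Ghost.}
In a state satisfying \eqref{eq:middle}, pick a variable $v$ of some remnant and let $U=\{v\}$. Let $R_1,\dots,R_r$ be the remnants on $v$, with literals $(v,a_j)\in R_j$. Put $R_j^-=R_j\setminus\{(v,a_j)\}$ and $P_j=P\setminus\{R_j,\dots,R_r\}$.

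We keep the main terms of the plain ghost rule, and rewrite the last part of \eqref{eq:ghost} as
\[
\one[z\ne x_v]\,\big(\bar A(x_v)-\bar A(z)\big)\,\bar B(x_v).
\]
Now expand both $\bar A$ and $\bar B$ as in \eqref{eq:first}. This gives one correction for each pair $(j,i)$ such that $R_j^-$ is consistent with $C_i$. It has $y=R_j^-\cup C_i$ and $\sigma'=(S_i,P_j|_{v=a_j})$, and it is of one of two kinds.
\begin{itemize}
\item If $(v,a_j)\in C_i$, the pair \emph{agrees}. The sign is $+$, and $G=\Omega_v\setminus\{a_j\}$.
\item Otherwise the pair \emph{conflicts}. The sign is $-$, and $G=\{a_j\}$.
\end{itemize}
We have $\bar\pi(y)\le p\,\pi(R_j^-\setminus C_i)$, since $\pi(R_j)\ge\eta\ge p$. At most $\ell$ indices $i$ agree with $j$. So for each $j$,
\begin{equation}\label{eq:anchor}
\sum_i\pi(G)\bar\pi(y)\le(1-\pi_v(a_j))\,\ell p+c_j,
\qquad\text{where } c_j=p\sum_{i\text{ conflicting with }j}\pi(R_j\setminus C_i).
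\end{equation}

The ghost discards $R_j$ with probability $1-\pi_v(a_j)$, and this will pay for the first part of \eqref{eq:anchor}. In case (a) it pays for $c_j$ as well. Indeed, if $(v,a)\in C_i$ with $a\ne a_j$, then $\pi(R_j\setminus C_i)\le\pi_v(a_j)\le\kappa\pi_v(a)$. Hence
\begin{equation}\label{eq:smooth}
c_j\le(1-\pi_v(a_j))\,\kappa\ell p .
\end{equation}
In case (a) the credits never change. In case (b) we lower the credit of $R_j$ by $10c_j/\eta$ in the main child with $z=a_j$. The next lemma shows that the credit lasts.

\begin{lemma}\label{lem:credit}
Follow one remnant along a path in the tree. The sum of its values $c_j$, over all applications of Rule 3 to its variables, is at most $16(p\Delta)^2+p\ell$.
\end{lemma}
\begin{proof}
Order the literals of its origin by the time at which they leave the remnant, placing last those that never leave. At any time the remnant $R$ is a final segment of this order. Let $q_u$ be the $\pi$-probability that $u$ is the last false literal of the origin, so that $\sum_uq_u\le1$. If all literals of $R\setminus C$ are true but some literal of $R$ is false, then the last false literal lies in $R\cap C$. Therefore
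\[
\pi(R\setminus C)\le\pi(R)+\sum_{u\in R\cap C}q_u .
\]
A constraint $C$ is counted only when $v$ is the unique variable on which it contradicts $R$, and then $v$ leaves $R$. So each $C$ is counted at most once, and at most $\Delta$ are counted in all. At these times $\pi(R)<16p\Delta$, and each $u$ lies in at most $\ell$ constraints. Sum the last display and multiply by $p$.
\end{proof}

So in case (b) a remnant loses at most $1280\big(16(p\Delta\sqrt\ell)^2+p\ell^2\big)<1$ of its credit.

\begin{lemma}
Rule 3 satisfies (G1).
\end{lemma}
\begin{proof}
For $a\in\Omega_v$, let $J_a=\{j:a_j=a\}$ and $\alpha_a=\sum_{j\in J_a}\psi(R_j)$. Let $\beta_a$ be the same sum after the credits are lowered, and put $\alpha=\sum_a\alpha_a$. Then
\[
8\eta|J_a|\le\beta_a\le\alpha_a\le17\eta\ell<0.14 .
\]
Setting $v=a$ in the remnants discards every $R_j$ with $j\notin J_a$. So the main child with $z=a$ has potential at most $e^{\beta_a-\alpha}\Psi(\sigma)$. Likewise, a correction with $j\in J_a$ has $\Psi(\sigma')\le e^{\alpha_a-\alpha}\Psi(\sigma)$.

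Note that $8e^{0.14}<10$. By \eqref{eq:corr} and \eqref{eq:anchor}, the sum in (G1) divided by $\Psi(\sigma)$ is at most
\[
e^{-\alpha}\Big(1+\sum_a\big[\pi_v(a)(e^{\beta_a}-1)+E_a\big]\Big),
\qquad E_a=10\sum_{j\in J_a}\big((1-\pi_v(a))\ell p+c_j\big).
\]
We claim that
\[
E_a\le(\alpha_a-\beta_a)+(1-\pi_v(a))\beta_a .
\]
In case (a) this follows from \eqref{eq:smooth} and $20\kappa\ell p\le8\eta$. In case (b) it follows from $\alpha_a-\beta_a\ge10\sum_{j\in J_a}c_j$ and $10\ell p\le8\eta$.

Since $\alpha_a-\beta_a\le e^{\alpha_a}-e^{\beta_a}$ and $\beta_a\le e^{\beta_a}-1$, each square bracket is at most $e^{\alpha_a}-1$. Finally $1+\sum_a(e^{\alpha_a}-1)\le e^\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:atomic}]
Rules 1--3 satisfy (G1). A correction removes from the intact set only constraints meeting one of two scopes, and at the root only neighbors of $C$. Every term removes an intact constraint, or removes or shortens a remnant. So (G2) holds with $L=2\Delta$, and $pL\le1/24$. By Theorem~\ref{thm:sampler} and $|\Ccal|\le\Delta n$, it remains to show that the cost is $\poly(k,Q,\Delta)$.

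A node has at most $Lh+1$ remnants, which we scan to select its rule. Passing to a child changes $O(\Delta)$ members, and we record the changes on a stack.

For a crossing, all terms share the factor $D$ (or $W_{\sigma-R}$ in Rule 1), which equals $1$ at both points. We evaluate the at most $\Delta$ remaining members. The first violated ones, together with the values of $x$ and $z$, identify the terms that equal $1$.

For \textsf{LeafSampling}, Rules 1 and 3 have at most $Q+\Delta^2$ terms, and we compute all their probabilities. In Rule 2 we draw $z\sim\pi$. If $z$ satisfies $R$, we take the main child $\sigma_i$ with probability $\Psi(\sigma_i)/\Psi(\sigma)$. Otherwise we propose each choice of $C_i$, $y\in F(C_i)$ and a sign with probability $4\bar\pi(y)/\pi(R)$; these sum to at most $1/2$. We then draw a fresh ghost, and accept the resulting child $\sigma_i$ with probability $\pi(y)\Psi(\sigma_i)/(2\bar\pi(y)\Psi(\sigma))$. This is at most $1$ by Lemma~\ref{lem:pin}. Omitted terms are rejected. Each term is thus chosen with the required probability.
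\end{proof}

\begin{corollary}\label{cor:uniform}
Consider an atomic CSP with uniform domains of size $Q$, in which every constraint has exactly $k\ge2$ variables. If $\ell\le2^{-10}Q^{k/2}$, then Theorem~\ref{thm:atomic} applies. This covers $k$-CNF formulas in which each literal occurs at most $2^{k/2-10}$ times, and $Q$-colorings of $k$-uniform hypergraphs of vertex degree at most $2^{-10}Q^{k/2}$.
\end{corollary}
\begin{proof}
Here $\kappa=1$, $p=Q^{-k}$ and $\Delta\le kQ\ell$. So $p\ell^2\le2^{-20}$ and $p\Delta\le2^{-10}k\,2^{1-k/2}\le2^{-8}$. For colorings, use one constraint for each edge and color. Then $\ell$ is the vertex degree.
\end{proof}

\subsection{General Constraint Satisfaction Problems}

\begin{theorem}\label{thm:general}
For every $b\ge1$ there is $c_b>0$ such that the following holds. Suppose that $\pi(y)\ge p^b$ for all $C\in\Ccal$ and $y\in\Omega_{\vbl(C)}$, and that $pd^2\le c_b$. Then a sample of law exactly $\mu_\Ccal$ can be drawn in expected time $\poly(Q,\Delta,\max_C|\Omega_{\vbl(C)}|)\cdot n$.
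\end{theorem}
\begin{proof}
Take $\eta=\sqrt p$ and $L=3k^3d$. The hypotheses give $k\le b\log_2(1/p)$, $\Delta\le kd$ and $p\le c_b$. So for small enough $c_b$ we have \eqref{eq:param}, $pL\le1/24$, and
\begin{equation}\label{eq:small}
dp\le\frac{\eta}{128\,b},\qquad k^6p^{1/4}\le\frac18 .
\end{equation}
Every assignment within two scopes has probability at least $p^{2b}$. Hence $\bar\pi=\pi$ on all pins, and Section~\ref{sec:basic} applies. For states satisfying \eqref{eq:middle} we use two new rules in place of Rule 3.

\paragraph*{Rule 4: Crowded Variables.}
If a variable $v$ lies in at least $k$ remnants, use the plain ghost rule on $\{v\}$. In the main children, lower the credit of each of these remnants by $8/k$.

A remnant loses a variable each time, so its credit stays at least $8$. The sum in (G1) is at most $(e^{-8\eta}+16pd)\Psi(\sigma)\le\Psi(\sigma)$.

\paragraph*{Rule 5: Ghosting One Remnant.}
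Otherwise, pick a remnant $R$ and put $f=f_R$ and $\theta=\pi(R)$. Let $\Ncal$ be the set of other remnants meeting $\vbl(R)$, and let $H=\prod_{R'\in\Ncal}(1-f_{R'})$. Let $U$ be the union of the scopes of $R$ and $\Ncal$, so that $|U|\le k^3$. Let $B_1,\dots,B_s$ be all remaining members meeting $U$, and let $B=\prod_i(1-f_{B_i})$. Then $W_\sigma=D\,H(x)B(x)(1-f(x))$.

Split $f(x)=(1-H(z))f(x)+H(z)f(x)$. To the second part apply \eqref{eq:ghost} with $f$ in place of $A$. This is allowed because $DH(x)H(z)$ is invariant under the swap. We obtain
\begin{align*}
W_\sigma\approx D\,H(x)\Big[&B(x)\big(1-H(z)f(z)\big)-\big(1-H(z)\big)f(x)B(x)\\
&-H(z)f(z)\bar B(x)+H(z)f(x)\bar B(x)\Big].
\end{align*}
The first summand is a main term with child $\sigma-R$. In the other three we expand $\bar B$ as in \eqref{eq:first}, and sum over the assignments $y$ that violate $R$, that violate $B_i$, or that violate both, respectively. Each state $\sigma'$ is obtained by deleting $R$ and possibly other members, so $\Psi(\sigma')\le e^{-8\eta}\Psi(\sigma)$. By \eqref{eq:corr}, the sum in (G1) is at most $e^{-8\eta}(1+8E)\Psi(\sigma)$, where
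\[
E=\theta\sum_{R'\in\Ncal}\pi(R')+\theta\sum_i\pi(B_i)+\sum_i\mathbb E_\pi[ff_{B_i}].
\]
It suffices to show that $E\le\eta$.

By \eqref{eq:middle} and \eqref{eq:small}, every remnant has probability at most $k\eta$. So the members on one variable have total probability at most $2k^2\eta$, and those meeting $U$ have total at most $2k^5\eta$. The first two sums in $E$ therefore contribute at most $2k^6p$.

For the third, give each variable the size $\ln(1/\min_a\pi_v(a))$. The total size of $\vbl(R)$ is at most $b\ln(1/p)$. Call $B_i$ \emph{close} if the variables it shares with $R$ have total size at least $\frac14\ln(1/p)$. Each variable lies in at most $d$ members, so at most $4bd$ of the $B_i$ are close. They meet $\vbl(R)$ and are not in $\Ncal$, so they are intact and contribute at most $p$ each. Every other $B_i$ has $\mathbb E_\pi[ff_{B_i}]\le p^{-1/4}\theta\,\pi(B_i)$. Altogether, by \eqref{eq:small},
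\[
E\le2k^6p+4bdp+2k^6p^{3/4}\le\eta .
\]

\paragraph*{Remaining Conditions.}
A correction removes at most $k^3d+2kd\le L$ intact constraints, and the rest of (G2) is as before. The cost is bounded as in the proof of Theorem~\ref{thm:atomic}, computing probabilities by enumerating the assignments of at most two scopes.

Only the factors $\pi(G_i)$ in Rule 5 are not computed. In \textsf{LeafSampling} we replace them by the upper bounds $1$, $\theta$ and $\sum_{R'\in\Ncal}\pi(R')$ used above, and correct by rejection. For the first bound, draw $z\sim\pi$ and test whether $z\in G_i$. For the second, do the same with $z$ conditioned to violate $R$. For the third, pick $R'\in\Ncal$ with probability proportional to $\pi(R')$, draw $z$ conditioned to violate it, and accept if $R'$ is the first violated member of $\Ncal$. Theorem~\ref{thm:sampler} now applies.
\end{proof}

\subsection{Optimality}

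The following consequence of known hardness results shows that neither term of $p(\ell^2+\Delta)$ can be reduced by more than a constant factor. Its first part also shows that the condition on $pd^2$ in Theorem~\ref{thm:general} is necessary, already for $b=1$.

\begin{proposition}\label{prop:hard}
Fix an integer $q\ge4$. Unless $\mathsf{NP}=\mathsf{RP}$, there is no perfect sampler with polynomial expected time for the satisfiable atomic CSPs with uniform domains of size $q$ in either of the following classes:
\begin{itemize}
\item[(1)] $p=q^{-2}$, $p\ell^2\le pd^2\le16$ and $p\Delta\le8/q$;
\item[(2)] $p=q^{-1}$, $p\ell^2\le16/q$ and $p\Delta\le4$.
\end{itemize}
\end{proposition}
\begin{proof}
(1) Take a graph of maximum degree $D=4q$, and forbid $x_u=x_v=1$ on every edge. The parameters are as stated. Up to a known factor, $Z_\Ccal$ is the hard-core partition function at fugacity $1/(q-1)$. By \cite{SS14}, unless $\mathsf{NP}=\mathsf{RP}$, this function has no fully polynomial randomized approximation scheme at any fugacity above $(D-1)^{D-1}/(D-2)^D$. That threshold is at most $4/(D-2)<1/(q-1)$.

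On the other hand, changing a value $1$ to $2$ shows that every ratio $Z_{S\cup\{C\}}/Z_S$ is at least $1/2$. A sampler would let us estimate these ratios, and so would give such a scheme.

(2) Satisfiability is $\mathsf{NP}$-complete for formulas with three distinct variables in each clause and at most four occurrences of each variable \cite{Tov84}. Enlarge each domain to $q$ values, and forbid each new value by a constraint on that variable alone. Then $p=1/q$, $\ell\le4$ and $\Delta\le3(q-2)+10\le4q$. A sampler would find a satisfying assignment.
\end{proof}

\end{document}
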